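\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=red,linkcolor=blue,linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}

\begin{document}

\title{Partial regularity and compactness for the supercritical $p$-Laplace equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $1<p<N$ and $q>Np/(N-p)$. We show that stationary solutions to $-\Delta_pu=|u|^{q-2}u$, of arbitrary sign, are $C^1$ outside a closed set of zero Hausdorff measure in dimension $N-pq/(q-p)$, both in the interior and up to a Dirichlet boundary. This extends a theorem of Pacard to $p\neq2$, where no monotonicity formula is known. We also obtain a Liouville theorem under the optimal energy growth, and we show that bounded sequences of stationary solutions are strongly precompact unless $q$ is the Sobolev exponent of a lower dimension.
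\tableofcontents
\end{abstract}

\section{Introduction}
The following exponents and symbols are fixed once and for all:
$$
\begin{array}{l}
\Delta_pu:={\rm div}(|\nabla u|^{p-2}\nabla u),\qquad 1<p<N,\qquad q>p^*:=Np/(N-p),\\
\\
\alpha:=p/(q-p),\qquad m:=pq/(q-p)=q\alpha=p(\alpha+1),\qquad d:=N-m,\\
\\
B(x,R):=\{y\in\R^N:|y-x|<R\},\qquad B_R:=B(0,R).
\end{array}
$$
The inequality $q>p^*$ is equivalent to $d>0$, and $\HH^d$ is the $d$-dimensional Hausdorff measure. We are concerned with the equation
\begin{equation}\label{eq}
-\Delta_pu=|u|^{q-2}u\quad\textrm{in}\quad\mathcal D'(\Omega),
\end{equation}
which is invariant under the scaling $u\mapsto t^\alpha u(t\,\cdot)$. Its Lagrangian and its stress tensor are
$$
L(u)=\frac{|\nabla u|^p}{p}-\frac{|u|^q}{q},\qquad T(u)=L(u)\,\Id-|\nabla u|^{p-2}\nabla u\otimes\nabla u .
$$
A solution $u\in W^{1,p}_{\rm loc}(\Omega)\cap L^q_{\rm loc}(\Omega)$ is called \emph{stationary} if it is also critical for inner variations, that is, if it satisfies the local Pohozaev identity
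\begin{equation}\label{stat}
\int_\Omega T(u):DX\dd x=0\qquad\textrm{for all } X\in C^1_c(\Omega;\R^N).
\end{equation}
Locally bounded solutions are $C^1$ and stationary. Since $q>p^*$, stationary solutions may be unbounded, and one would like to know how large their singular set can be.

For $p=2$ the answer goes back to Pacard \cite{P1,P2}, who proved that positive stationary solutions are smooth outside a closed set of dimension at most $d$; see \cite{GL} for variable coefficients. This is the counterpart of the theorems of Evans \cite{E} and Bethuel \cite{B} on stationary harmonic maps. The blow-up analysis of bounded sequences, in the manner of Lin \cite{Lin}, is due to Wang and Wei \cite{WW}, and the fine structure of the singular set has been studied by Fu, Wang and Zhang \cite{FWZ}. These results on \eqref{eq} rest on Pacard's monotonicity formula. For a $C^1$ solution and any $p$ one has
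\begin{equation}\label{mono}
\frac{\mathrm d}{\mathrm dR}\Big(R^{-d}\int_{B_R}L(u)\Big)=R^{-d-1}\int_{\partial B_R}|\nabla u|^{p-2}\,\partial_ru\,(R\,\partial_ru+\alpha u).
\end{equation}
When $p=2$ the right hand side is the integral of a square, up to the derivative of a multiple of $R^{-d-1}\int_{\partial B_R}u^2$. When $p\ne2$ the weight $|\nabla u|^{p-2}$ destroys this structure, and no substitute is known. We refer to Le \cite{Le} for a recent discussion of this obstacle. For $p\geq2$ he circumvents it, by barriers, for entire solutions such that $|x|^\alpha|u(x)|$ is small at infinity, and in this way he completes the classification of finite Morse index solutions begun in \cite{DFSV}. Without stability or a pointwise bound, the following question has, as far as we know, remained open.

\begin{question}
Let $p\neq2$. Is every stationary solution to \eqref{eq} regular outside a closed set of zero $\HH^d$ measure?
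\end{question}

\subsection{Main results}
We give a positive answer for all $1<p<N$ and $q>p^*$, with no assumption on the sign of the solution. Two settings are treated together.

\medskip
\noindent\textbf{(A)} $\Omega\subset\R^N$ is open and $u\in W^{1,p}_{\rm loc}(\Omega)\cap L^q_{\rm loc}(\Omega)$. A stationary solution is one which satisfies \eqref{eq} and \eqref{stat}. We set $\Omega^*=\Omega$.

\medskip
\noindent\textbf{(B)} $\Omega$ is a bounded domain of class $C^2$ with exterior unit normal $\nu$, and $u\in W^{1,p}_0(\Omega)\cap L^q(\Omega)$ is extended by zero. A stationary solution is one which satisfies \eqref{eq} and
\begin{equation}\label{statB}
\int_\Omega T(u):DX\dd x\le0\qquad\textrm{for all } X\in C^1_c(\R^N;\R^N)\textrm{ with }X\cdot\nu\geq0\textrm{ on }\partial\Omega .
\end{equation}
We set $\Omega^*=\overline\Omega$.

\medskip
\noindent Condition \eqref{statB} says that the inner variations which preserve the Dirichlet condition do not lower the energy to first order. It holds for all bounded solutions, see \eqref{poh} below. In both settings $\Sing(u)$ is the set of points of $\Omega^*$ having no neighbourhood on which $u$ is essentially bounded. This set is relatively closed in $\Omega^*$.

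\begin{theorem}\label{main}
In setting {\bf (A)} or {\bf (B)}, let $u$ be a stationary solution. Then $u\in C^1(\Omega^*\setminus\Sing(u))$, its gradient is locally H\"older continuous there, and
$$\HH^{N-\frac{pq}{q-p}}\big(\Sing(u)\big)=0 .$$
\end{theorem}

\noindent This follows from an estimate which requires smallness of the energy on a single ball.

\begin{theorem}\label{epsreg}
There are $\eps_0,C>0$ depending only on $N,p,q$ and, in setting {\bf (B)}, a radius $R_0>0$ depending also on $\Omega$, with the following property. Call $B(x_0,R)$ \emph{admissible} if $B(x_0,R)\subset\Omega$ in setting {\bf (A)}, and if $R\le R_0$ in setting {\bf (B)}. If $u$ is a stationary solution, $B(x_0,R)$ is admissible and
$$R^{-d}\int_{B(x_0,R)}|u|^q\le\eps_0,$$
then
$$\|u\|_{L^\infty(B(x_0,R/2))}\le C\Big(R^{-N}\int_{B(x_0,R)}|u|^q\Big)^{1/q}.$$
\end{theorem}

\noindent On the whole space and on the half-space $\R^N_+=\{x_N>0\}$ we deduce a Liouville theorem.

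\begin{theorem}\label{liouville}
Let $\eps_0$ be as in Theorem \ref{epsreg}. Then $u\equiv0$ in each of the following cases:
\begin{itemize}
\item[$i)$] $u$ is a stationary solution on $\R^N$ and $\displaystyle\liminf_{R\to\infty}R^{-d}\int_{B_R}|u|^q<\eps_0$;
\item[$ii)$] $u\in C^1(\overline{\R^N_+})$ solves \eqref{eq} in $\R^N_+$, vanishes on $\partial\R^N_+$, and
$$\liminf_{R\to\infty}R^{-d}\int_{B_R\cap\R^N_+}|u|^q<\eps_0/2.$$
\end{itemize}
\end{theorem}

\noindent In the supercritical range, part $i)$ contains \cite[Theorem 2]{Le}: the pointwise decay is replaced by an integral condition along one sequence of radii, and $p<2$ is allowed.

For $q=p^*$ compactness is lost by concentration at points, see \cite{MW}. Our last result shows that for $q>p^*$ it can be lost only for finitely many exponents. For $p=2$ the interior statement is in \cite{WW}.

\begin{theorem}\label{compact}
In setting {\bf (A)} or {\bf (B)}, let $\{u_k\}_k$ be a sequence of stationary solutions which is bounded in $L^q_{\rm loc}(\Omega^*)$. Then there are a solution $u$ to \eqref{eq}, a relatively closed set $\Sigma\subset\Omega^*$ of locally finite $\HH^d$ measure and a nonnegative Radon measure $\omega$ carried by $\Sigma$ such that, along a subsequence, $u_k\to u$ in $C^1_{\rm loc}(\Omega^*\setminus\Sigma)$ and
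$$|\nabla u_k|^p\dd x\rightharpoonup|\nabla u|^p\dd x+\omega,\qquad |u_k|^q\dd x\rightharpoonup|u|^q\dd x+\omega$$
as measures. Moreover
\begin{itemize}
\item[$i)$] if $m$ is not an integer, then $\omega=0$, $\HH^d(\Sigma)=0$, $u_k\to u$ strongly in $W^{1,p}_{\rm loc}(\Omega^*)\cap L^q_{\rm loc}(\Omega^*)$, and $u$ is stationary;
\item[$ii)$] if $m$ is an integer, then $\Sigma$ is countably $d$-rectifiable and $\omega=\theta\,\HH^d\res\Sigma$ with $\theta\geq c(N,p,q)>0$.
\end{itemize}
\end{theorem}

\begin{remark}\label{ex}
Let $j$ be an integer with $m<j\le N$, and write $x=(x',x'')\in\R^j\times\R^{N-j}$. The function
$$u(x)=\big[\alpha^{p-1}(j-m+\alpha)\big]^{\frac1{q-p}}\,|x'|^{-\alpha}$$
is a stationary solution on $\R^N$. Indeed it is a classical solution for $x'\ne0$, its energy is locally finite, and the boundary terms on $\{|x'|=\delta\}$ in \eqref{eq} and \eqref{stat} are $O(\delta^{j-m})$. Its energy on $B_R$ is a constant times $R^d$, so the rate in Theorem \ref{liouville} $i)$ is optimal. For $j=\lfloor m\rfloor+1$, the dimension of its singular set is the largest integer below $d$, which approaches $d$ as $m\uparrow j$. When $p=2$ and $m$ is not an integer, the homogeneity of blow-up limits improves the bound $d$ to this integer \cite{WW,FWZ}. We do not obtain this refinement for $p\ne2$.
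\end{remark}

\begin{remark}
If $m$ is an integer, then $q=mp/(m-p)$ is the Sobolev exponent of $\R^m$. Let $U$ be a Talenti function \cite{T} solving \eqref{eq} on $\R^m$. Then $u_k(x)=k^\alpha U(kx')$, $x'\in\R^m$, is bounded in $L^q_{\rm loc}(\R^N)$ and concentrates on a $d$-plane. Hence $\omega\neq0$ does occur for each exponent in Theorem \ref{compact} $ii)$.
\end{remark}

\noindent We do not look for a monotone quantity. After integration in $R$, the term of \eqref{mono} without a sign becomes a weighted integral of $|\nabla u|^p-|u|^q$, and we bound this integral from below by testing the equation with a truncation of $u$. For $q=p^*$, truncation and Sobolev's inequality show that each nodal domain carries a definite amount of energy, as in Farina, Mercuri and Willem \cite[Theorem 1.1]{FMW}. We need a version of this technique at every level of $|u|$, on cubes whose size depends on the level. It controls all the levels which correspond to scales where the energy is already known to be small. The higher levels enter with a small weight, and an induction on the scale closes the argument.

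\section{Test functions, level sets and the Pohozaev inequality}\label{prelim}
Unless otherwise stated, $C$ and $c$ denote positive constants depending only on $N,p,q$.

We use two known facts on bounded solutions. First, near any point of $\Omega^*$ where it is bounded, a solution has a H\"older continuous gradient, with estimates depending on its local $L^\infty$ norm; see \cite{Di,To} in the interior and \cite{Li} at the boundary. Second, $C^1$ solutions satisfy Pohozaev's identity \cite{DMS}: in setting {\bf (A)} they satisfy \eqref{stat}, and in setting {\bf (B)}, if $u\in C^1(\overline\Omega)$,
\begin{equation}\label{poh}
\int_\Omega T(u):DX=-\Big(1-\frac1p\Big)\int_{\partial\Omega}|\nabla u|^p\,X\cdot\nu\qquad\textrm{for all }X\in C^1_c(\R^N;\R^N).
\end{equation}

The proof of Theorem \ref{epsreg} uses only the following properties of a rescaled solution, where $0\le\kappa\le1$.

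\medskip
\noindent$\mathbf{(H_\kappa)}$ The function $u\in W^{1,p}(B_8)\cap L^q(B_8)$ vanishes outside an open set $\mathcal O\subset B_8$, and
\begin{equation}\label{H1}
\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi=\int|u|^{q-2}u\,\varphi
\end{equation}
for every compactly supported $\varphi\in W^{1,p}(B_8)$ such that $|\varphi|$ is bounded by a multiple of $|u|$. Furthermore there is $n\in C^1(B_8;\R^N)$ with $|n|+|Dn|\le\kappa$ such that
\begin{equation}\label{H2}
\int T(u):DX\le0\qquad\textrm{for}\quad X(x)=\psi(x)\big(x-y+|x-y|^2n(x)\big),
\end{equation}
whenever $y\in\mathcal O$ and $0\le\psi\in C^1_c(B_8)$.

\begin{lemma}\label{rescale}
Let $u$ be a stationary solution and $\tilde u(x)=t^\alpha u(x_1+tx)$. In setting {\bf (A)}, if $\overline{B(x_1,8t)}\subset\Omega$, then $\tilde u$ satisfies $\mathbf{(H_0)}$. In setting {\bf (B)} there is $c_\Omega>0$ such that $\tilde u$ satisfies $\mathbf{(H_\kappa)}$ for all $x_1\in\R^N$ and $0<t\le c_\Omega\kappa$.
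\end{lemma}
\begin{proof}
By truncation and approximation, \eqref{eq} can be tested with every compactly supported function of $W^{1,p}(\Omega)\cap L^q(\Omega)$ and, in setting {\bf (B)}, with every function of $W^{1,p}_0(\Omega)\cap L^q(\Omega)$. In the latter setting, a function of $W^{1,p}(\R^N)$ dominated by a multiple of $|u|$ vanishes outside $\Omega$, hence belongs to $W^{1,p}_0(\Omega)$. This gives \eqref{H1}. In setting {\bf (A)}, \eqref{H2} holds with $\mathcal O=B_8$ and $n=0$.

In setting {\bf (B)}, $\Omega$ satisfies an exterior sphere condition of some radius $a>0$. For $x\in\partial\Omega$ and $y\in\Omega$, the inequality $|y-x-a\nu(x)|\geq a$ reads
$$(x-y)\cdot\nu(x)+|x-y|^2/(2a)\geq0 .$$
Let $\bar\nu\in C^1_c(\R^N;\R^N)$ be an extension of $\nu$. Then \eqref{statB} applies to every nonnegative $C^1_c$ multiple of $x-y+|x-y|^2\bar\nu(x)/(2a)$. After scaling, this is \eqref{H2} with $\mathcal O=B_8\cap t^{-1}(\Omega-x_1)$ and $n(x)=t\,\bar\nu(x_1+tx)/(2a)$, whose $C^1$ norm is $O(t)$.
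\end{proof}

\noindent The next lemma does not involve the equation. It compares the two parts of the energy at a level which is reached only on a small portion of a cube.

\begin{lemma}\label{level}
Let $Q$ be a cube of diameter $h$, let $\lambda>0$, and let $u\in W^{1,p}(Q)$ satisfy $\int_Q|u|^q\le2^{-q-1}\lambda^q|Q|$. Then
$$\int_{Q\cap\{\lambda<|u|\le2\lambda\}}|u|^q\le C\,h^p\lambda^{q-p}\int_{Q\cap\{\lambda/2<|u|<\lambda\}}|\nabla u|^p .$$
\end{lemma}
\begin{proof}
By Chebyshev's inequality, $g=\min\{(|u|-\lambda/2)_+,\lambda/2\}$ vanishes on at least half of $Q$. Poincar\'e's inequality then gives
$$(\lambda/2)^p\,|Q\cap\{|u|>\lambda\}|\le\int_Qg^p\le Ch^p\int_Q|\nabla g|^p=Ch^p\int_{Q\cap\{\lambda/2<|u|<\lambda\}}|\nabla u|^p .$$
It remains to multiply by $2^{p+q}\lambda^{q-p}$.
\end{proof}

\section{Small energy propagates to all scales}\label{morrey}
In this section $u$ satisfies $\mathbf{(H_\kappa)}$. We set
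$$\eps=\int_{B_6}\big(|\nabla u|^p+|u|^p+|u|^q\big),\qquad \mu(E)=\int_{E\cap B_6}\big(|\nabla u|^p+|u|^q\big),\qquad\gamma=\min\Big\{\frac12,\frac1\alpha\Big\}.$$
The following estimate takes the place of the monotonicity formula.

\begin{prop}\label{prop}
There are $\kappa_1,\eps_1\in(0,1]$ and $C$, depending only on $N,p,q$, such that if $\kappa\le\kappa_1$ and $\eps\le\eps_1$, then
$$\mu(B(y,r))\le C\eps\,r^d\qquad\textrm{for all }y\in\mathcal O\cap B_1\textrm{ and all }r>0 .$$
\end{prop}

\noindent We first prove the inductive step.

\begin{lemma}\label{step}
There is $C_*=C_*(N,p,q)\geq1$ and, for every $K\geq1$, there is $\eta_K=\eta_K(N,p,q)>0$ with the following property. Let $0<\eta\le\eta_K$, $0<r\le1$ and $y\in\mathcal O$ with $|y|\le3$. Assume that
\begin{align}
\mu(B(y,t))&\le4^d\eta\,t^d&&\textrm{for all }t\geq r,\label{a}\\
\mu(B(x,t))&\le\eta\,t^d&&\textrm{for all }x\in\mathcal O\textrm{ and }t\geq\ell(x):=4r+|x-y|^2.\label{b}
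\end{align}
Then
$$r^{-d}\mu(B(y,r))\le C_*\big(\eps+\kappa\eta+K^{-\gamma}\eta\big).$$
\end{lemma}

\begin{proof}
No constant $C$ in this proof depends on $r$, $\eta$, $K$, or on the parameter $\sigma$ introduced in Step 3. Put
$$z=x-y,\qquad\varrho=(r^2+|z|^2)^{1/2},\qquad w=\varrho^{-d},\qquad s=\varrho^\alpha|u|,\qquad\chi=\max\{1,s\}^{-\gamma}.$$
Fix $\zeta\in C^1_c(B(y,2))$ with $0\le\zeta\le1$, $|\nabla\zeta|\le2$ and $\zeta=1$ on $B(y,1)$. Note that $B(y,2)\subset B_6$, that $\varrho\le\sqrt5$ on $B(y,2)$, and that $\varrho\geq1$ where $\nabla\zeta\neq0$. Since $r>0$, the integrals
$$I=\int|\nabla u|^p\,\chi w\zeta,\qquad J=\int|u|^q\,\chi w\zeta$$
are finite. By \eqref{a}, the integral of $w\dd\mu$ over each shell $\{2^ir\le\varrho<2^{i+1}r\}$, $i\geq0$, is at most $8^d\eta$. Summing two geometric series we get
\begin{equation}\label{dyadic}
\int_{B(y,2)}\big[(r/\varrho)^{\alpha\gamma}+\varrho^{\alpha\gamma}\big]\,w\dd\mu\le C\eta .
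\end{equation}

\medskip
\noindent\emph{Step 1: the Pohozaev inequality.} Write $L=L(u)$, $T=T(u)$ and $G=|\nabla u|^p-|u|^q$. We have $D(wz)=w(\Id-d\,z\otimes z/\varrho^2)$, $\,{\rm tr}\,T=NL-|\nabla u|^p$ and $Tz\cdot z\le L|z|^2$. Therefore
$$T:D(wz)\geq w\Big(NL-|\nabla u|^p-d\,\frac{|z|^2}{\varrho^2}L\Big)=w\Big(mL-|\nabla u|^p+d\,\frac{r^2}{\varrho^2}L\Big).$$
Since $m/p-1=m/q=\alpha$ and $1/p-1/q=1/m$,
$$mL-|\nabla u|^p=\alpha G,\qquad L=\frac{|\nabla u|^p+|u|^q}{2m}+\frac12\Big(\frac1p+\frac1q\Big)G .$$
It follows that
\begin{equation}\label{pointwise}
T:D(wz)\geq\frac{d}{2m}\,\frac{r^2}{\varrho^2}\,w\big(|\nabla u|^p+|u|^q\big)+GW,\qquad W:=\Big[\alpha+\frac d2\Big(\frac1p+\frac1q\Big)\frac{r^2}{\varrho^2}\Big]w .
\end{equation}
The new weight satisfies $\alpha w\le W\le Cw$ and $|\nabla W|\le Cw/\varrho$.

Apply \eqref{H2} with $\psi=w\zeta$, and recall that $|T|\le C(|\nabla u|^p+|u|^q)$. The terms containing $\nabla\zeta$ are bounded by $C\eps$. As $\alpha\gamma\le1$, on $B(y,2)$ we have $|D(w|z|^2n)|\le C\kappa\varrho w\le C\kappa\varrho^{\alpha\gamma}w$, so by \eqref{dyadic} the remaining term containing $n$ is bounded by $C\kappa\eta$. Finally, on $B(y,r)$ we have $\zeta=1$ and $r^2\varrho^{-2}w\geq cr^{-d}$. Thus \eqref{pointwise} yields
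\begin{equation}\label{step1}
c\,r^{-d}\mu(B(y,r))+\int GW\zeta\le C(\eps+\kappa\eta).
\end{equation}

\medskip
\noindent\emph{Step 2: testing with a truncation.} We claim that
\begin{equation}\label{step2}
\int GW\zeta\geq\frac\alpha4I-C_1J-C\eps,\qquad C_1=C_1(N,p,q).
\end{equation}
The function $\varrho^\alpha\chi u$ is a Lipschitz, piecewise $C^1$ function of $\varrho^\alpha u$. Hence $\chi u\in W^{1,p}(B_8)$ and, almost everywhere,
$$\nabla(\chi u)=\nabla u\ \textrm{ on }\{s\le1\},\qquad\nabla(\chi u)=(1-\gamma)\chi\nabla u-\alpha\gamma\,\chi u\frac{\nabla\varrho}{\varrho}\ \textrm{ on }\{s>1\}.$$
Taking $\varphi=(u-\chi u)W\zeta$ in \eqref{H1} we obtain
\begin{align*}
\int GW\zeta=\ &\int|\nabla u|^{p-2}\nabla u\cdot\nabla(\chi u)\,W\zeta-\int|u|^q\chi W\zeta\\
&-\int(1-\chi)u\,|\nabla u|^{p-2}\nabla u\cdot\nabla(W\zeta).
\end{align*}
Since $\gamma\le1/2$, $|\nabla\varrho|\le1$ and $\chi=1$ on $\{s\le1\}$, this gives
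$$\int GW\zeta\geq\frac\alpha2I-CJ-C\int_{\{s>1\}}\frac{|u|}{\varrho}\,|\nabla u|^{p-1}w\zeta-C\eps,$$
where the term with $\nabla\zeta$ has been estimated through $|u||\nabla u|^{p-1}\le|u|^p+|\nabla u|^p$. Now $1+1/\alpha=q/p$ and $\gamma\le1/\alpha$, so on $\{s>1\}$
$$|u|/\varrho=|u|^{q/p}s^{-1/\alpha}\le|u|^{q/p}\chi .$$
The last integral is therefore at most $I^{1-1/p}J^{1/p}$, and Young's inequality proves \eqref{step2}.

\medskip
\noindent\emph{Step 3: estimate of $J$.} Let $0<\sigma\le1$. We claim that, if $\eta$ is small enough in terms of $N,p,q,\sigma,K$, then
\begin{equation}\label{step3}
J\le C_2\,\sigma^{q-p}(I+J)+C_2\big(K^{-\gamma}\eta+\eps\big),\qquad C_2=C_2(N,p,q).
\end{equation}
The contribution of $\{|z|\geq1/2\}$ to $J$ is at most $C\eps$, and $u=0$ outside $\mathcal O$. We cover $\mathcal O\cap B(y,1/2)$ by its three subsets
$$E_1=\{s\le\sigma\},\qquad E_2=\{s>\sigma,\ \ell^\alpha|u|\le K\},\qquad E_3=\{\ell^\alpha|u|>K\},$$
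and call $J_1,J_2,J_3$ their contributions.

\smallskip
\emph{Low levels.} We have ${\rm div}(z\varrho^{-d-p})\geq(N-d-p)\varrho^{-d-p}=p\alpha\,\varrho^{-d-p}$. Integrating by parts and using H\"older's inequality, we get Hardy's inequality
$$\int|f|^p\varrho^{-p}w\le\alpha^{-p}\int|\nabla f|^pw$$
for compactly supported $f\in W^{1,p}(\R^N)$. Take $f=v\zeta$ with $v=\min\{|u|,\varrho^{-\alpha}\}$. On $\{s\le1\}$ we have $|\nabla v|^p=|\nabla u|^p\chi$ almost everywhere, while on $\{s>1\}$
$$|\nabla v|^p\le\alpha^p\varrho^{-m}=\alpha^p|u|^qs^{-q}\le\alpha^p|u|^q\chi .$$
Hence $\int|\nabla f|^pw\le C(I+J+\eps)$. On $E_1$ we have $f=|u|$ and $|u|^{q-p}\le\sigma^{q-p}\varrho^{-p}$, so that
$$J_1\le C\sigma^{q-p}(I+J+\eps).$$

\smallskip
\emph{Intermediate levels.} Let $\tau=\frac14(\sigma/2)^{1/\alpha}$. For each $\lambda=2^i$, $i\in\mathbb Z$, partition $\R^N$ into congruent cubes of diameter $h=\tau\lambda^{-1/\alpha}$. Let $Q$ be one of these cubes which contains a point $x_Q\in E_2$ with $\lambda<|u(x_Q)|\le2\lambda$.

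From $s(x_Q)>\sigma$ we get $\varrho(x_Q)>(\sigma/(2\lambda))^{1/\alpha}=4h$. This has two consequences. Since $\varrho(x_Q)<2$, we have $h<1/2$, so $Q\subset B(y,1)$ and $\zeta=1$ on $Q$. Since $\varrho$ is $1$-Lipschitz, $3/4\le\varrho/\varrho(x_Q)\le5/4$ on $Q$, and so the values of $\chi w$ at any two points of $Q\cap\{\lambda/2<|u|\le2\lambda\}$ have ratio at most $C$.

From $\ell(x_Q)^\alpha|u(x_Q)|\le K$ we get $t:=(K/\lambda)^{1/\alpha}\geq\ell(x_Q)$. Also $t>h$. Thus $Q\subset B(x_Q,t)$, and \eqref{b} gives
$$\int_Q|u|^q\le\eta K^{d/\alpha}\lambda^{-d/\alpha}=\eta K^{d/\alpha}N^{N/2}\tau^{-N}\,\lambda^q|Q|,$$
because $q-N/\alpha=-d/\alpha$. Suppose that
\begin{equation}\label{etasmall}
\eta\le2^{-q-1}N^{-N/2}\tau^NK^{-d/\alpha}.
\end{equation}
Then Lemma \ref{level} applies, with $h^p\lambda^{q-p}=\tau^p\le\sigma^{q-p}$, and we obtain
$$\int_{Q\cap\{\lambda<|u|\le2\lambda\}}|u|^q\chi w\zeta\le C\sigma^{q-p}\int_{Q\cap\{\lambda/2<|u|<\lambda\}}|\nabla u|^p\chi w\zeta .$$
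As $\lambda$ and $Q$ vary, the sets on the left cover $E_2$ and the sets on the right are pairwise disjoint. Hence $J_2\le C\sigma^{q-p}I$.

\smallskip
\emph{High levels.} On $E_3$ we have $\chi\le s^{-\gamma}\le K^{-\gamma}(\ell/\varrho)^{\alpha\gamma}$, and $\ell/\varrho\le4r/\varrho+\varrho$. By \eqref{dyadic}, $J_3\le CK^{-\gamma}\eta$. The claim \eqref{step3} follows.

\medskip
\noindent\emph{Step 4: conclusion.} Fix $\sigma=\sigma(N,p,q)$ so that $C_2\sigma^{q-p}\le\min\{1/2,\alpha/(8C_1)\}$, and let $\eta_K$ be the right hand side of \eqref{etasmall}. By \eqref{step3}, $C_1J\le\frac\alpha4I+C(K^{-\gamma}\eta+\eps)$. Then \eqref{step2} gives $\int GW\zeta\geq-C(K^{-\gamma}\eta+\eps)$, and the lemma follows from \eqref{step1}.
\end{proof}

\noindent Lemma \ref{step} needs information on balls which are not centred at $y$. For this reason we let the set of centres shrink with the radius.

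\begin{proof}[Proof of Proposition \ref{prop}]
We may assume $\eps>0$. Choose
$$K=(3C_*)^{1/\gamma},\qquad\kappa_1=\frac1{3C_*},\qquad\eps_1=\min\Big\{1,\frac{\eta_K}{3C_*}\Big\},\qquad\eta=3C_*\eps .$$
Then $\eta\le\eta_K$ and $C_*(\eps+\kappa\eta+K^{-\gamma}\eta)\le\eta$. We prove by induction on $i\geq0$ that
\begin{equation}\label{ind}
\mu(B(x,t))\le\eta\,t^d\qquad\textrm{whenever}\quad x\in\mathcal O,\quad t\geq4^{-i},\quad|x|\le1+2\sqrt t .
\end{equation}
For $i=0$ this holds because $\mu(\R^N)\le\eps\le\eta$. Assume it for some $i$, and let $4^{-i-1}\le r<4^{-i}$ and $y\in\mathcal O$ with $|y|\le1+2\sqrt r$. In particular $r\le1$ and $|y|\le3$. If $t\geq r$, then \eqref{ind} applies to $B(y,4t)$, which gives \eqref{a}. If $x\in\mathcal O$ and $t\geq4r+|x-y|^2$, then $t\geq4^{-i}$ and
$$|x|\le1+2\sqrt r+|x-y|\le1+2\sqrt t,$$
which gives \eqref{b}. By Lemma \ref{step}, $\mu(B(y,r))\le\eta r^d$. So \eqref{ind} holds for $i+1$. Points of $\mathcal O\cap B_1$ are allowed in \eqref{ind} for every radius, and the proposition is proved.
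\end{proof}

\section{Local bounds and proof of Theorems \ref{main}, \ref{epsreg} and \ref{liouville}}
We shall use the Fefferman--Phong inequality in the form proved by Chiarenza and Frasca \cite{CF}. If $1<a\le N/p$ and $V\geq0$, then for all $v\in W^{1,p}(\R^N)$
\begin{equation}\label{FP}
\int V|v|^p\le C(N,p,a)\sup_{x,r}\Big(r^{pa-N}\int_{B(x,r)}V^a\Big)^{1/a}\int|\nabla v|^p .
\end{equation}
It allows us to pass from Proposition \ref{prop} to a pointwise bound, by the arguments of Brezis--Kato \cite{BK} and Moser (see \cite{S}).

\begin{lemma}\label{bound}
There is $\eps_2=\eps_2(N,p,q)>0$ such that, if $u$ satisfies $\mathbf{(H_\kappa)}$ with $\kappa\le\kappa_1$ and $\int_{B_8}|u|^q\le\eps_2$, then
$$\|u\|_{L^\infty(B_{1/4})}\le C\|u\|_{L^p(B_1)}.$$
\end{lemma}
\begin{proof}
Let $b\geq0$, $M>0$, $g=\min\{|u|,M\}^b$ (with $g=1$ if $b=0$), and $0\le\xi\in C^1_c(B_8)$. Taking $\varphi=ug^p\xi^p$ in \eqref{H1} and using Young's inequality, we find
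\begin{equation}\label{cacc}
\int|\nabla u|^pg^p\xi^p\le2\int|u|^qg^p\xi^p+C\int|u|^pg^p|\nabla\xi|^p .
\end{equation}
With $b=0$, this and H\"older's inequality show that the number $\eps$ of Section \ref{morrey} satisfies $\eps\le C(\eps_2+\eps_2^{p/q})$. We take $\eps_2$ so small that Proposition \ref{prop} applies.

Let $V=|u|^{q-p}$ on $B_1$ and $V=0$ elsewhere, and let $a=m/p\in(1,N/p)$, so that $V^a=|u|^q$ on $B_1$ and $pa-N=-d$. If $B(x,r)$ contains a point $y\in\mathcal O\cap B_1$, then it lies in $B(y,2r)$; otherwise $V=0$ on it. Hence Proposition \ref{prop} and \eqref{FP} give
\begin{equation}\label{form}
\int V|v|^p\le C\eps^{p/m}\int|\nabla v|^p\qquad\textrm{for all }v\in W^{1,p}(\R^N).
\end{equation}
Now let $\xi$ be supported in $B_1$ and set $v=ug\xi$. Since $|\nabla(ug)|\le(1+b)g|\nabla u|$, \eqref{cacc} yields
\begin{equation}\label{moser}
\int|\nabla v|^p\le C(1+b)^p\Big(\int V|v|^p+\int|u|^{p(1+b)}|\nabla\xi|^p\Big).
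\end{equation}
Put $p_i=p\,(p^*/p)^i$ and fix $i_0$ with $p_{i_0}>N/\alpha$. If $\eps_2$ is small enough, \eqref{form} allows us to absorb the term containing $V$ whenever $p(1+b)\le p_{i_0}$. We apply Sobolev's inequality, let $M\to\infty$, and repeat this for $p(1+b)=p_0,\dots,p_{i_0-1}$ on shrinking balls. The outcome is
$$\|u\|_{L^{p_{i_0}}(B_{1/2})}\le C\|u\|_{L^p(B_1)}\le C .$$
So the norm of $V$ in $L^{p_{i_0}/(q-p)}(B_{1/2})$ is at most $C$, and $p_{i_0}/(q-p)>N/p$. By the inequalities of H\"older, Sobolev and Young, for $v$ supported in $B_{1/2}$ and $0<\delta<1$,
$$\int V|v|^p\le\delta\int|\nabla v|^p+C\delta^{-C}\int|v|^p .$$
Inserting this in \eqref{moser} with $\delta=c(1+b)^{-p}$ and letting $M\to\infty$, we get
$$\big\||u|^{1+b}\xi\big\|^p_{L^{p^*}}\le C(1+b)^{C}\int|u|^{p(1+b)}\big(\xi^p+|\nabla\xi|^p\big)$$
for all $b\geq0$ and all $\xi$ supported in $B_{1/2}$. With $r_i=\frac14+2^{-i-2}$, this implies
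$$\|u\|_{L^{p_{i+1}}(B_{r_{i+1}})}\le C^{(i+1)/p_i}\|u\|_{L^{p_i}(B_{r_i})}\qquad\textrm{for all }i\geq0 .$$
Since $\sum_i(i+1)/p_i<\infty$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Let $\eps_0=16^{-d}\eps_2$ and, in setting {\bf (B)}, $R_0=16c_\Omega\kappa_1$. Fix $x_1\in B(x_0,R/2)$, and set $t=R/16$ and $\tilde u(x)=t^\alpha u(x_1+tx)$. We have $\overline{B(x_1,8t)}\subset B(x_0,R)$ and
$$\int_{B_8}|\tilde u|^q=t^{-d}\int_{B(x_1,8t)}|u|^q\le\eps_2 .$$
By Lemmas \ref{rescale} and \ref{bound}, $\|\tilde u\|_{L^\infty(B_{1/4})}\le C\|\tilde u\|_{L^q(B_8)}$. As $\alpha+d/q=N/q$, this reads
$$\|u\|_{L^\infty(B(x_1,t/4))}\le Ct^{-N/q}\|u\|_{L^q(B(x_0,R))}.$$
The point $x_1$ being arbitrary, the estimate is proved.
\end{proof}

\noindent We recall a standard density theorem \cite[Theorem 6.9]{Ma}. If $\vartheta$ is a Radon measure and $E$ is a Borel set, then
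\begin{equation}\label{density}
\limsup_{R\to0}R^{-d}\vartheta\big(\overline{B(x,R)}\big)\geq\eps_0\ \textrm{ for all }x\in E\quad\Longrightarrow\quad\HH^d(E)\le C\vartheta(E).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
The regularity of $u$ outside $\Sing(u)$ was recalled in Section \ref{prelim}. If $x\in\Sing(u)$, Theorem \ref{epsreg} gives $\int_{B(x,R)}|u|^q>\eps_0R^d$ for all small $R$. By \eqref{density}, every compact set $E\subset\Sing(u)$ satisfies $\HH^d(E)\le C\int_E|u|^q<\infty$. Since $d<N$, the set $E$ is Lebesgue negligible, and the same inequality then gives $\HH^d(E)=0$. Finally, $\Sing(u)$ is a countable union of compact sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville}]
$i)$ Theorem \ref{epsreg} applies on $B_{R_k}$ for some sequence $R_k\to\infty$, and gives $|u|\le CR_k^{-\alpha}$ on $B_{R_k/2}$. Hence $u\equiv0$.\\
$ii)$ The odd extension of $u$ is a $C^1$ solution on $\R^N$. It is therefore stationary, and $i)$ applies to it.
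\end{proof}

\section{Bounded sequences and proof of Theorem \ref{compact}}
\subsection{Measures whose divergence is a measure}
The structure of the defect measure will be read off from the rank of the limiting stress tensor. Let $\mathcal I^j$ be the $j$-dimensional integral-geometric measure. For a Borel set $E$ one has $\mathcal I^j(E)=0$ if $\HH^j(E)=0$. By the Besicovitch--Federer projection theorem \cite[Theorem 18.1]{Ma}, the same holds if $\HH^j(E)<\infty$ and $E$ is purely $j$-unrectifiable. The following result is due to Arroyo-Rabasa, De Philippis, Hirsch and Rindler.

\begin{lemma}[\cite{ADHR}]\label{rank}
Let $\mathcal T$ be an $\R^{N\times N}$-valued Radon measure on an open set $\mathcal U\subset\R^N$, whose distributional divergence is a Radon measure. Let $j\in\{1,\dots,N\}$, and let $E\subset\mathcal U$ be a Borel set with $\mathcal I^j(E)=0$. Then the matrix $\mathrm d\mathcal T/\mathrm d|\mathcal T|$ has rank less than $j$ at $|\mathcal T|$-almost every point of $E$.
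\end{lemma}

\noindent This is \cite[Theorem 1.3]{ADHR} for the operator $(\mathcal T,f)\mapsto{\rm div}\,\mathcal T-f$. Indeed, the $j$-wave cone of this operator consists of the pairs $(M,f)$ such that $\ker M$ meets every $j$-dimensional subspace nontrivially, that is, such that ${\rm rank}\,M<j$. The use of the projection theorem below also follows \cite{ADHR}.

\subsection{Proof of Theorem \ref{compact}}
\begin{proof}[Proof of Theorem \ref{compact}]
Let $\mathcal U=\Omega$ in setting {\bf (A)} and $\mathcal U=\R^N$ in setting {\bf (B)}. Testing the equation as in \eqref{cacc} with $b=0$, we see that $\{u_k\}_k$ is bounded in $W^{1,p}_{\rm loc}(\mathcal U)$. Along a subsequence, $u_k\to u$ weakly in $W^{1,p}_{\rm loc}(\mathcal U)\cap L^q_{\rm loc}(\mathcal U)$ and strongly in $L^p_{\rm loc}(\mathcal U)$, and
$$|u_k|^q\dd x\rightharpoonup\vartheta,\qquad|\nabla u_k|^{p-2}\nabla u_k\otimes\nabla u_k\dd x\rightharpoonup\mathcal A$$
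as measures on $\mathcal U$. The values of $\mathcal A$ are symmetric nonnegative matrices.

\medskip
\noindent\emph{Step 1: the concentration set.} Define
$$\Sigma=\big\{x\in\mathcal U:\ \vartheta\big(\overline{B(x,R)}\big)\geq\eps_0R^d\ \textrm{ whenever }B(x,2R)\textrm{ is admissible}\big\},\qquad\omega=\vartheta\res\Sigma .$$
Clearly $\Sigma\subset\Omega^*$. If the inequality fails for some $x$ and $R$, it fails for all nearby centres and a slightly smaller radius, so $\Sigma$ is relatively closed. In that case $\int_{B(x,R)}|u_k|^q<\eps_0R^d$ for large $k$. Theorem \ref{epsreg} and the gradient estimates recalled in Section \ref{prelim} then show that $u_k\to u$ in $C^1_{\rm loc}(\Omega^*\setminus\Sigma)$. By \eqref{density},
\begin{equation}\label{lower}
\HH^d\res\Sigma\le C\omega .
\end{equation}
In particular $\Sigma$ has locally finite $\HH^d$ measure and is Lebesgue negligible. Consequently
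$$\vartheta=|u|^q\dd x+\omega,\qquad\mathcal A=|\nabla u|^{p-2}\nabla u\otimes\nabla u\dd x+\mathcal A\res\Sigma .$$
Moreover $u_k\to u$ and $\nabla u_k\to\nabla u$ almost everywhere. Hence $|\nabla u_k|^{p-2}\nabla u_k$ and $|u_k|^{q-2}u_k$ converge weakly, in $L^{p/(p-1)}_{\rm loc}$ and $L^{q/(q-1)}_{\rm loc}$ respectively, to the corresponding expressions in $u$. So $u$ solves \eqref{eq}.

\medskip
\noindent\emph{Step 2: the two defects are equal.} For $\psi\in C^1_c(\mathcal U)$, test the equations for $u_k$ and $u$ with $u_k\psi$ and $u\psi$. We obtain
\begin{align*}
\int\big(|\nabla u_k|^p-|u_k|^q\big)\psi&=-\int u_k|\nabla u_k|^{p-2}\nabla u_k\cdot\nabla\psi\\
&\longrightarrow-\int u|\nabla u|^{p-2}\nabla u\cdot\nabla\psi=\int\big(|\nabla u|^p-|u|^q\big)\psi .
\end{align*}
Thus $|\nabla u_k|^p\dd x\rightharpoonup|\nabla u|^p\dd x+\omega$. In other words, $\mathcal A\res\Sigma=A\,\omega$, where $A(x)$ is a symmetric nonnegative matrix of trace one.

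\medskip
\noindent\emph{Step 3: the limiting stress tensor.} By the previous steps,
$$T(u_k)\dd x\rightharpoonup\mathcal T:=T(u)\dd x+\Big(\frac1m\Id-A\Big)\omega .$$
In setting {\bf (A)}, \eqref{stat} gives ${\rm div}\,\mathcal T=0$. In setting {\bf (B)}, let $X\in C^1_c(\R^N;\R^N)$ and let $\bar\nu$ be as in the proof of Lemma \ref{rescale}. Applying \eqref{statB} to $\|X\|_\infty\bar\nu\pm X$ we get
$$\Big|\int T(u_k):DX\Big|\le\|X\|_\infty\Big|\int T(u_k):D\bar\nu\Big| ,$$
and the last integral is bounded uniformly in $k$. So in both settings ${\rm div}\,\mathcal T$ is a Radon measure on $\mathcal U$.

Since $A\geq0$ and ${\rm tr}\,A=1$, the number $1/m$ has multiplicity at most $\lfloor m\rfloor$ as an eigenvalue of $A$. Therefore
$${\rm rank}\Big(\frac1m\Id-A\Big)\geq j:=N-\lfloor m\rfloor\geq1\qquad\omega\textrm{-almost everywhere}.$$
In particular $\omega$ and $|\mathcal T|\res\Sigma$ have the same null sets. By Lemma \ref{rank},
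\begin{equation}\label{ac}
\omega(E)=0\qquad\textrm{for every Borel set }E\subset\Sigma\textrm{ with }\mathcal I^j(E)=0 .
\end{equation}

\medskip
\noindent Proof of $i)$. If $m$ is not an integer, then $j>d$, and so $\HH^j(\Sigma)=0$. By \eqref{ac} and \eqref{lower}, $\omega=0$ and $\HH^d(\Sigma)=0$. Thus $\int|\nabla u_k|^p\psi\to\int|\nabla u|^p\psi$ and $\int|u_k|^q\psi\to\int|u|^q\psi$ for all $0\le\psi\in C_c(\mathcal U)$, and the convergence is strong by uniform convexity. Then $T(u_k)\to T(u)$ in $L^1_{\rm loc}(\mathcal U)$, and $u$ is stationary.

\medskip
\noindent Proof of $ii)$. If $m$ is an integer, then $j=d$. By \eqref{ac}, $\omega$ is absolutely continuous with respect to $\HH^d\res\Sigma$, and by \eqref{lower} its density $\theta$ is at least $1/C$. Every compact subset of $\Sigma$ has finite $\HH^d$ measure, so it is the union of a countably $d$-rectifiable set and a purely $d$-unrectifiable Borel set $E$, see \cite[Theorem 15.6]{Ma}. Since $\mathcal I^d(E)=0$, \eqref{ac} and \eqref{lower} give $\HH^d(E)=0$. Hence $\Sigma$ is countably $d$-rectifiable.
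\end{proof}

\end{document}
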